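# Invariant foliations of cohomologically hyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a cohomologically hyperbolic rational self-map of a complex projective manifold. We show that every $f$-invariant foliation, of any dimension and codimension, is built from algebraic fibrations and linear foliations on semi-abelian varieties. No assumption is made on the singularities or on the transverse structure. This extends the Kummer and Lattès rigidity of foliated surfaces to all dimensions, and proves the conjecture of Lo Bianco, Pereira, Rousseau and Touzet for these maps.

## 1. Introduction

Let $X$ be a complex projective manifold of dimension $d$ and $f:X\dashrightarrow X$ a dominant rational map. Which singular holomorphic foliations $\mathcal F$ can $f$ preserve?

**Known results.** For surfaces the answer is due to Brunella [Br], Cantat–Favre [CF] and Favre–Pereira [FP]. It uses the birational geometry of foliated surfaces.

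In higher dimension, Lo Bianco, Rousseau and Touzet [LRT] studied codimension one foliations with a transversely projective structure. With Pereira [LPRT], they proved that such a foliation is *virtually transversely additive* if its rational symmetries have infinite action on the set of leaves. This means that it is defined by a closed rational 1-form on a generically finite cover. They conjectured that the transverse structure is unnecessary.

**Conjecture** [LPRT, §1.5]. *If $f$ preserves a codimension one foliation $\mathcal F$ and no iterate of $f$ fixes the general leaf, then $\mathcal F$ is virtually transversely additive.*

They proved this when general orbit closures have dimension at most two, and for non-invertible endomorphisms of manifolds with Picard group $\mathbb Z$. In arbitrary codimension, the results I know of concern Anosov automorphisms with holomorphic stable and unstable foliations [Ca1], particular threefold maps [BCK], and foliations of adjoint general type [LPRT].

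**New results.** Let $\lambda_0,\dots,\lambda_d$ be the dynamical degrees of $f$. The map is *cohomologically hyperbolic*, or *hyperbolic* for short, if one of them is strictly larger than all the others. Examples include polarized endomorphisms, regular polynomial automorphisms, birational surface maps with $\lambda_1>1$, and birational threefold maps with $\lambda_1\ne\lambda_2$.

A *cover* of $(X,f)$ is a generically finite dominant map $X'\dashrightarrow X$ together with a lift $f'$ of an iterate of $f$. We write $\mathcal F'$ for the pull-back of $\mathcal F$.

A foliation is *purely transcendental* if no algebraic curve through a very general point is tangent to it. Every foliation is canonically the pull-back of a purely transcendental one, $\mathcal F^{tr}$, by a rational fibration, and $f$ descends to the base [LPRT, §2]. The rank of $\mathcal F^{tr}$ is zero exactly when $\mathcal F$ is algebraically integrable. So it suffices to treat purely transcendental foliations.

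**Theorem A.** *Let $f$ be hyperbolic, and let $\mathcal F$ be a purely transcendental invariant foliation of positive rank. There is a Galois cover $(X',f')$, whose group $\Gamma$ commutes with $f'$, and a generically free action of a semi-abelian variety $A$ on $X'$, normalized by $\Gamma$, such that:*

1. *$f'(a\cdot x)=\sigma(a)\cdot f'(x)$ for an isogeny $\sigma$ of $A$;*
2. *$A$ preserves $\mathcal F'$;*
3. *the elements of $\operatorname{Lie}A$ tangent to $\mathcal F'$ form a proper subspace whose exponential is Zariski dense in $A$.*

The foliation spanned by $\mathcal F'$ and $\operatorname{Lie}A$ descends to $X'/A$. The induced map is again hyperbolic, unless $X'/A$ is a point. Iterating decomposes any invariant foliation into finitely many algebraic and linear pieces.

**Corollary B.** *Let $f$ be hyperbolic, and suppose that no iterate preserves a fibration $X\dashrightarrow Z$ with $0<\dim Z<d$. If $f$ preserves a foliation $\mathcal F$ of rank $0<r<d$, then $X$ is birational to a finite quotient of a semi-abelian variety $A$. An iterate of $f$ is induced by an affine map of $A$, and $\mathcal F$ by a linear foliation.*

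**Corollary C.** *The Conjecture holds for hyperbolic maps. More precisely, an invariant codimension one foliation is either algebraically integrable, or the pull-back of a linear foliation under a dominant map $X\dashrightarrow A/\Gamma$, with $A$ semi-abelian and $\Gamma$ finite. This map semiconjugates an iterate of $f$ to a map induced by an affine map of $A$.*

An *eigenfield* is a nonzero rational vector field $v$ with $Df\cdot v=\lambda\, v\circ f$ for some $\lambda\in\mathbb C^*$. Half of the proof is the following statement.

**Theorem D.** *Let $f$ be hyperbolic and let $\mathfrak e$ be the span of its eigenfields. There is a semi-abelian variety $G$ acting generically freely on a birational model of $X$, with $\mathfrak e\subset\operatorname{Lie}G$, and an isogeny $\sigma$ of $G$ with $f(g\cdot x)=\sigma(g)\cdot f(x)$.*

Some hypothesis on $f$ is needed in Theorem A, as the maps $\mathrm{id}\times g$ show. The Conjecture for non-hyperbolic maps is not settled here.

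**Method.** Transcendence of the leaves gives an invariant plurisubharmonic (psh) Finsler metric on $T_{\mathcal F}$ (§3). Hyperbolicity forces invariant positively curved Hermitian metrics to be flat (§2). Cartan's classification of primitive pseudogroups then yields an eigenfield (§4), which we integrate by an arithmetic argument (§5). Combining flatness with an arithmetic algebraicity criterion is inspired by Druel [Dr] and Höring–Peternell [HP]. We use neither reduction of singularities nor minimal models for foliations.

## 2. Consequences of hyperbolicity

From now on $f$ is hyperbolic, except in §3. Identities involving $f$ are meant on a nonempty Zariski open set, and we change birational models freely. A *quotient* is a dominant map $X\dashrightarrow Z$ semiconjugating an iterate of $f$ to a self-map of $Z$.

**Lemma 2.1.**

(a) *Covers and positive-dimensional quotients are hyperbolic. In particular, an equivariant map to a Grassmannian with a linear action, or to a semi-abelian variety with a translation, is constant.*

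(b) *There is no quotient with one-dimensional fibres on which $f$ has degree one.*

(c) *If $V$ is a finite-dimensional $f^*$-stable space of rational tensors of a given type, then evaluation at a general point is injective on $V$.*

*Proof.* Parts (a) and (b) follow from the product formula $\lambda_k(f)=\max_j\lambda_j(f_Z)\lambda_{k-j}(f|X/Z)$ of [DN]. In (c), the kernel of evaluation defines an equivariant map to a Grassmannian of $V$. So this kernel is constant, hence zero. ∎

A *Cartier b-class* is a numerical divisor class on a projective birational model over $X$, identified with its pull-backs. Write $\alpha\le\beta$ if $\beta-\alpha$ is pseudo-effective. Fix a very ample $L$, and put
$$L_n=f^{n*}L,\qquad \delta_j(n)=L_n^j\cdot L^{d-j}.$$
Thus $\lambda_j=\lim\delta_j(n)^{1/n}$.

Spread out $(X,f,L)$ over a finitely generated ring $R\subset\mathbb C$. A *generic sequence of reductions* consists of the geometric fibres over a sequence of closed points that eventually leaves every proper closed subset of $\operatorname{Spec}R$. Along such a sequence, each $\delta_j(n)$ eventually equals its value in characteristic zero.

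**Lemma 2.2.** *Let $(X_i,f_i)$ be the constant sequence $(X,f)$ or a generic sequence of reductions. There are no nef Cartier b-classes $\alpha_i$ on $X_i$ with both of the following properties:*

- *$\alpha_i\cdot L^{d-1}\to1$;*
- *for each $n$, in every intersection number formed from $L,L_n,\alpha_i,f_i^{n*}\alpha_i$, replacing a factor $f_i^{n*}\alpha_i$ by $\alpha_i$ changes the value by $o(1)$.*

*Proof.* Suppose they exist. Siu's inequality gives $\alpha_i\le CL$, hence $f_i^{n*}\alpha_i\le CL_n$, with $C$ independent of $i$ and $n$. Pass to a subsequence along which all the intersection numbers converge. In their limits, write $\alpha$ for either class. A factor $\alpha$ can then be bounded above by $CL$ or by $CL_n$, as we choose.

Let $\lambda_k$ be the largest dynamical degree. For nef classes in any characteristic, [JL] gives
$$(N^d)\,(N_1^k\cdot N_2^{d-k})\le\tbinom dk\,(N_1^k\cdot N^{d-k})\,(N^k\cdot N_2^{d-k}).$$
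So, for $M=L+t\alpha_i$ with $t>0$, the sequence $\binom dk(f_i^{n*}M)^k\cdot M^{d-k}/M^d$ is submultiplicative in $n$. Use this to bound $\delta_k(nm)$, let $i\to\infty$, and then let $m\to\infty$. We get
$$\lambda_k^n\le\tbinom dk\,\frac{(L_n+t\alpha)^k\cdot(L+t\alpha)^{d-k}}{(L+t\alpha)^d}.$$

Let $\nu\ge1$ be maximal with $\alpha^\nu\cdot L^{d-\nu}>0$. Terms with more than $\nu$ factors $\alpha$ vanish, since $L_n\le C_nL$. Letting $t\to\infty$ gives
$$\lambda_k^n\le C'\max_{a+b=\nu}\ \alpha^\nu\cdot L_n^{k-a}\cdot L^{d-k-b},$$
with $C'$ independent of $n$. If $a\ge1$, replace $a-1$ factors $\alpha$ by $CL_n$ and the others by $CL$. If $a=0$, replace one by $CL_n$ and the others by $CL$. Thus
$$\lambda_k^n\le C''\max(\delta_{k-1}(n),\delta_{k+1}(n)),$$
where the second term is absent if $k=d$. This contradicts hyperbolicity. ∎

**Lemma 2.3.**

(a) *Let $u$ be psh on a Zariski open set, with at most logarithmic growth at the boundary. If $u\circ f=u+c$ for a constant $c$, then $u$ is constant.*

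(b) *Let $T$ be a closed positive $(1,1)$-current on $X$ with class in $N^1(X)_{\mathbb R}$. If $f^*T=T$ on a Zariski open set, then $T$ is a finite combination of divisors.*

*Proof.* Let $T$ be any closed positive $(1,1)$-current with class in $N^1(X)_{\mathbb R}$. On each smooth model, pull back $T$ and remove its divisorial part. The resulting classes are movable [Bou] and compatible under push-forward. So they form a nef b-class $\alpha(T)$, which is a decreasing limit of nef Cartier b-classes, with convergence of intersection numbers [DF]. This construction commutes with pull-back by $f$. By Lemma 2.2, if $f^*\alpha(T)=\alpha(T)$, then $\alpha(T)\cdot L^{d-1}=0$. In that case $T$ is a countable sum of divisors.

(a) Let $w=\max(u,a)$ with $a\in\mathbb R$. Adding a boundary divisor to $dd^cw$ gives a positive current $T$. The class $\alpha(T)$ is represented by the b-divisor recording the logarithmic pole orders of $w$. It is invariant because $w\circ f-w$ is bounded. Hence $w$ is pluriharmonic on a Zariski open set. Being bounded below, it is constant. Since $a$ is arbitrary, $u$ is constant.

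(b) We know that $T=\sum a_D[D]$. We now use Jouanolou's counting argument, as in [Ca2]. Let $U$ be a Zariski open set where $f$ is étale and $f^*T=T$. For each $a>0$, the finite sum $\sum_{a_D=a}D$ equals its pull-back on $U$.

If infinitely many $a$ occur, these sums span an infinite-dimensional space. Its cohomologically trivial elements $D$ have potentials $u_D$. The functions $u_D\circ f-u_D$ are pluriharmonic on $U$ with logarithmic singularities, so they lie in a finite-dimensional space. Thus $u_D\circ f=u_D$ for some $D\ne0$, contradicting (a). ∎

**Lemma 2.4.** *Let $\rho$ be a unitary local system on a Zariski open set $U$, with $f^*\rho\cong\rho$. Then $\rho$ has finite monodromy, and $f$ lifts to the cover that trivializes it.*

*Proof.* Shrinking $U$ does not change the monodromy group $\Pi$, so $f$ induces an endomorphism of $\Pi$. The intersection of all subgroups of index at most a given bound has finite index and is stable under all endomorphisms. Hence $f$ lifts to the corresponding cover. This gives the last assertion once $\Pi$ is known to be finite. By Selberg's lemma, it also lets us assume that $\Pi$ is torsion-free with connected Zariski closure.

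We first enlarge $U$, as in [Bru]. Assume that $D=X\setminus U$ has simple normal crossings. At each stratum, the local monodromies define a map $\mathbb Z^l\to\Pi$ with saturated kernel. Take a smooth projective toroidal modification for which the intersection of each kernel with its cone is a union of cones. Then delete from $D$ the components with trivial monodromy. Now no product of the local monodromies at a stratum, with positive exponents, is trivial.

Since $f^*\rho\cong\rho$, no divisor of $U$ is mapped into $D$. So $f$ is a morphism $U\to U$ outside codimension two. In particular, $f^*$ preserves each space $H^0(X,\Omega^1_X(\log D)^{\otimes m})$. By Lemma 2.1(c), no two elements of such a space have a nonconstant function as their ratio.

The Zariski closure of $\Pi$ is reductive. Suppose it is not a torus, so that $\pi_1(U)$ has a Zariski dense representation in a semisimple group. By Cadorel–Deng–Yamanoi [CDY, Corollary B], a proper modification of a finite étale cover of $U$ then has a dominant morphism to a positive-dimensional variety of log general type. We may take the cover Galois. Pull back two log pluricanonical forms with nonconstant ratio, obtaining logarithmic tensors $\tau_1,\tau_2$. For $c\in\mathbb C$, the symmetric product of the Galois conjugates of $\tau_1+c\tau_2$ descends to a logarithmic tensor on $(X,D)$. Two of these products have nonconstant ratio, a contradiction.

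So $\rho$ is a sum of characters, each fixed by some $f^n$. If one has infinite order, then $f^n_*-1$ is not surjective on $H_1(U,\mathbb Q)$. The quasi-Albanese variety of $U$ then has a positive-dimensional quotient on which $f^n$ acts by translation. This contradicts Lemma 2.1(a). ∎

A singular Hermitian metric on a torsion-free sheaf $\mathcal E$ is *positively curved* if $\log|\xi|$ is psh for all local sections $\xi$ of $\mathcal E^*$. Its determinant then has positive curvature current. Where $\mathcal E$ is locally free and this current vanishes, the metric is smooth and flat ([Ra]; [CaP, §2.2]).

**Proposition 2.5.** *Let $\mathcal E$ be a torsion-free sheaf on $X$ with a positively curved metric. Suppose that a rational isomorphism $f^*\mathcal E\dashrightarrow\mathcal E$ multiplies the metric by a constant. Then, on some cover, $\mathcal E$ has a rational frame of eigensections.*

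*Proof.* By Lemma 2.3(b), the curvature of the determinant vanishes on a Zariski open set. There the metric defines an invariant unitary local system. Pass to the cover given by Lemma 2.4.

A flat section has constant norm, so its pairing with any local section of $\mathcal E^*$ is locally bounded, including at the boundary. Hence it is rational. Finally, $f^*$ acts on the space of flat sections by a similarity, which is diagonalizable. ∎

## 3. An invariant Finsler metric

Let $\mathcal F$ have rank $r\geq1$, and let $\mathbb P(T_{\mathcal F})$ be its bundle of tangent lines. We regard a psh weight on $\mathcal O(1)$ as a psh function $\varphi$ on $T_{\mathcal F}\setminus0$ with $\varphi(tv)=\varphi(v)+\log|t|$.

Choose a generically bijective morphism $(L^{-a})^{\oplus r}\to T_{\mathcal F}$. It identifies $\mathbb P(T_{\mathcal F})$ birationally with $X\times\mathbb P^{r-1}$, and $\mathcal O(1)$ with $\Lambda=L^a\boxtimes\mathcal O(1)$. Every section of $\operatorname{Sym}^mT_{\mathcal F}^*$ over the regular locus of $\mathcal F$ gives a global section of $\Lambda^m$. If $r=1$, we take $\Lambda=T_{\mathcal F}^*$ instead.

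**Proposition 3.1.** *Let $f$ be any dominant rational map preserving a foliation $\mathcal F$ that is not algebraically integrable. Then $\Lambda$ has a psh weight $\varphi$ with $\varphi\circ Df=\varphi+c$ for a constant $c$.*

*Proof.* We start with the standard count from algebraicity criteria [Bo, CP]. Let $\mathcal G\subset X\times X$ be the germ, along the diagonal of the regular locus, of pairs of points on the same local leaf. It has dimension $d+r$, and its Zariski closure has dimension $e>d+r$. So the sections of $L^j\boxtimes L^j$ restrict on $\mathcal G$ to a space of dimension at least $c_0j^e$, with $c_0>0$.

A section whose restriction vanishes to order exactly $m$ along the diagonal has a leading form in $\operatorname{Sym}^mT_{\mathcal F}^*\otimes L^{2j}$. These forms lie in a space of dimension $O((m+j)^{d+r-1})$. Summing over $m$, we find sections $s_j$ with nonzero leading forms $q_j$, of orders $m_j$ satisfying $m_j/j\to\infty$.

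Use a smooth metric on $L$. After normalization and extraction, the weights $m_j^{-1}\log|q_j|$ converge in $L^1$ to a psh weight $\varphi_0$ on $\Lambda$.

For fixed $n$, the form $q_j\circ Df^n$ is the leading form of $(f^n\times f^n)^*s_j$. So it is a section of $\Lambda^{m_j}\otimes(f^{n*}L)^{2j}$, where $f^{n*}L$ now denotes the line bundle on $X$. The twist disappears in the limit. Therefore $\varphi_n=\varphi_0\circ Df^n$ is a psh weight on the same bundle $\Lambda$, for every $n$.

Psh weights on $\Lambda$ form a compact set modulo constants. Let $\varphi$ be a limit of the normalized averages $\psi_N=N^{-1}\sum_{n<N}\varphi_n-c_N$. The differences
$$\psi_N\circ Df-\psi_N=(\varphi_N-\varphi_0)/N$$
tend to zero modulo constants. So $\varphi\circ Df-\varphi$ is constant. ∎

## 4. Finding an eigenfield

**Proposition 4.1.** *If $\mathcal F$ is invariant, purely transcendental and of positive rank, then on some cover there is an eigenfield tangent to $\mathcal F$.*

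We use a leafwise version of Malgrange's pseudogroup [Ma]. Its construction begins with the usual Picard–Vessiot argument.

**Lemma 4.2.** *Let $E$ be a principal bundle under a linear algebraic group, over a Zariski open subset of $X$. Suppose $f$ has a lift to $E$ commuting with the group. Let $P$ be a minimal nonempty invariant closed subset of the generic fibre. Then $P$ is a torsor under an algebraic subgroup $H$. On a cover we can choose $P$ with $H$ connected, and then every invariant rational function on $P$ is constant.*

*Proof.* By minimality $P$ has pure dimension. Counting components shows that $f(P_x)=P_{f(x)}$ for general $x$. The closure of $P_x^{-1}P_x$ in the structure group is therefore an invariant function of $x$, and is constant by Lemma 2.1(a). For a general element $\gamma$ of any of its components, $P\gamma$ meets $P$. Minimality gives $P\gamma=P$. So $P$ is a torsor under its stabilizer $H$.

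A periodic component of $P/H^0$ is a cover on which the group reduces to a subgroup of $H^0$. After finitely many such steps, $H$ is connected. An invariant function on $P$ is then constant on the fibres, since otherwise a level set would contradict minimality. So it comes from $X$ and is constant. ∎

Suppose $H$ is connected and acts on a projective variety $Z$. Then every invariant ideal sheaf on $P\times_HZ$ comes, over a Zariski open subset of $X$, from an $H$-invariant ideal sheaf on $Z$. Indeed, it defines an invariant map from $P$ to the Hilbert scheme of $Z$, which must be constant.

**The Lie algebra.** Let $E_k$ be the principal bundle of $k$-jets of local parametrizations $(\mathbb C^r,0)\to X$ of leaves. Choose minimal invariant subsets $P_k\subset E_k$, with $P_{k+1}$ lying over $P_k$, and let $H_k$ be their groups. The maps $P_{k+1}\to P_k$ are onto by minimality. On a cover we may assume $H_1$ connected. All $H_k$ are then connected, since the kernels of $H_k\to H_1$ are unipotent.

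The Lie algebra $W_r$ of formal vector fields on $\mathbb C^r$ acts on the tower $(E_k)$ by infinitesimal reparametrization, and this action commutes with $f$. A point $p\in E_{k+1}$ identifies $W_r/\mathfrak m^{k+1}W_r$ with the tangent space, at the image of $p$, of the part of $E_k$ above the leaf. For $p\in P_{k+1}$, the subspace tangent to $P_k$ is an invariant function of $p$, hence constant.

It follows that the formal vector fields tangent to the tower $(P_k)$ form a closed transitive subalgebra $\mathfrak l\subset W_r$. Its isotropy algebra is $\mathfrak l_0=\varprojlim\operatorname{Lie}H_k$, and
$$T_{\mathcal F}=P_1\times_{H_1}V,\qquad V=\mathfrak l/\mathfrak l_0 .$$
A subalgebra between $\mathfrak l_0$ and $\mathfrak l$ gives an $H_1$-stable subspace of $V$. The associated subbundle of $T_{\mathcal F}$ is invariant and involutive.

*Proof of Proposition 4.1.* We use induction on $r$. If $r=1$, apply Propositions 3.1 and 2.5 to $T_{\mathcal F}^*$ and dualize.

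Let $r\ge2$. It suffices to find, on a cover, a proper nonzero invariant subfoliation. We may therefore assume that $\mathfrak l_0$ is a maximal subalgebra of $\mathfrak l$.

We claim that there is a smooth irreducible $H_1$-stable closed subvariety $Z\subset\mathbb P(V)$ with the following properties, where $Y=P_1\times_{H_1}Z$.

(i) Either $Z$ is homogeneous, or $r$ is odd and $Z=\mathbb P(V)$ has two orbits, a hyperplane and its complement.

(ii) $\mathcal O_Y(1)$ has a psh weight $\varphi$ with $\varphi\circ Df=\varphi+c$, which extends to a psh weight on a line bundle over a smooth compactification $\bar Y\to X$.

*Suppose $\dim\mathfrak l=\infty$.* By Cartan's classification of infinite primitive Lie algebras [Gu], $\mathfrak l$ is one of the following: the algebra $W_r$; the algebra preserving a volume form or a symplectic form, exactly or up to a constant; or the contact algebra. So $Z=\mathbb P(V)$ satisfies (i), with two orbits only in the contact case. Proposition 3.1 gives (ii).

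*Suppose $\dim\mathfrak l<\infty$.* The tower stabilizes to an $H$-torsor $P$, on which $\mathfrak l$ acts by pointwise independent invariant vector fields. Let $B\subset H$ be a Borel subgroup, with Lie algebra $\mathfrak b$. There is a subalgebra $\mathfrak q\supset\mathfrak b$ with $\dim\mathfrak q/\mathfrak b=1$ and $\mathfrak q\not\subset\mathfrak l_0$. Indeed, if $\mathfrak b$ lies in a strictly larger solvable subalgebra $\mathfrak b'$, apply Lie's theorem to $\mathfrak b'/\mathfrak b$. Otherwise $\mathfrak l_0$ is a proper parabolic subalgebra, and a suitable minimal parabolic works.

The algebra $\mathfrak q$ defines an invariant foliation by curves on $P/B$. Its leaves project to curves tangent to $\mathcal F$, so it is not algebraically integrable. Let $Z$ be the $H$-orbit of the line defined by $\mathfrak q$ in $V$. It is closed because $B$ fixes that line. The cotangent bundle of the foliation by curves is the pull-back of $\mathcal O_Y(1)$ under $P/B\to Y$.

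Apply Proposition 3.1 on a compactification of $P/B$. The resulting weight is constant on the compact connected fibres of $P/B\to Y$, so it descends to $Y$. Its growth at the boundary is at most logarithmic, so it extends after twisting by a boundary divisor. This proves the claim.

In the two-orbit case, let $a$ be the generic Lelong number of $\varphi$ along the hyperplane subbundle. Suppose first that $a\ge1$. If $\beta$ is a local leafwise 1-form defining the hyperplanes, then $\varphi-\log|\beta|$ is psh and constant on the fibres. Thus $\varphi$ defines a positively curved metric on the line spanned by $\beta$, which extends over $X$ after a boundary twist. By Proposition 2.5, on a cover we can take $\beta$ to be an eigenform. If its leafwise differential vanishes, $\ker\beta$ is the required subfoliation. Otherwise $\ker d\beta$ is, since $r$ is odd.

In the remaining cases, consider the multiplier ideal $\mathcal I(m\varphi)$. It is invariant, so it comes generically from an $H_1$-invariant ideal $I_m$ on $Z$. This ideal is trivial if $Z$ is homogeneous. Otherwise it is the $\lfloor ma\rfloor$-th power of the ideal of the hyperplane, with $a<1$. In both cases $K_Z(m)\otimes I_m$ is very ample for large $m$.

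By the Berndtsson–Păun–Takayama theorem, in the form [HPS, Theorem 21.1], the fibrewise $L^2$ metric on
$$\mathcal E=\pi_*\big(K_{\bar Y/X}(m)\otimes\mathcal I(m\varphi)\big),\qquad \pi:\bar Y\to X,$$
is positively curved. By (ii), $f$ multiplies it by a constant. So on a cover $\mathcal E$ has a frame of eigensections.

Their zero divisors, in the linear system of $K_Z(m)\otimes I_m$, are invariant and ample on the general fibre of $Y$, and have no common point there. Intersect them one at a time. The last nonempty intersection misses an ample divisor, so it is finite on the general fibre. A periodic component of it is a cover carrying an invariant line field tangent to $\mathcal F$. This is the required subfoliation. ∎

## 5. Proof of Theorem D

By Lemma 2.1(c), $\mathfrak e$ has a finite basis of eigenfields $v_1,\dots,v_k$, independent at a general point. We may assume $k\ge1$. A bracket of eigenfields is zero or an eigenfield, so $\mathfrak e$ is a Lie algebra. Let $\mathcal D$ be the rank $k$ foliation on $X\times X$ spanned by the fields $(v_i,v_i)$. The main point is to prove that $\mathcal D$ is algebraically integrable.

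Fix an affine open set $X^0$ on which the $v_i$ are regular.

### Step 1. Continuation of the flows

Let $v$ be one of the $v_i$, with eigenvalue $\lambda$ and local flow $g_t$. Then $f\circ g_t=g_{\lambda t}\circ f$. For $x\in X^0$, let $R_n(x)$ be the supremum of the $\rho$ such that $(y,t)\mapsto f^n(g_ty)$ extends meromorphically to the product of a neighbourhood of $x$ with $\{|t|<\rho\}$.

**Claim.** *$R_n\to\infty$ uniformly on compact subsets of $X^0$.*

By the Hartogs–Levi theorem [Si], $-\log R_n$ is psh or identically $-\infty$. These functions decrease with $n$. Cauchy's existence theorem bounds $-\log R_0$ by a function of logarithmic growth. Moreover,
$$R_{n+1}=|\lambda|^{-1}R_n\circ f.$$
So the limit $u$ satisfies $u\circ f=u-\log|\lambda|$. If $u\equiv-\infty$, the claim follows by upper semicontinuity. Otherwise Lemma 2.3(a) gives $u=-\log\rho_0$ for a constant $\rho_0$, and $|\lambda|=1$.

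To exclude this, fix $x$ and $n$ with $R_n(x)>0.9\rho_0$. Choose finitely many $t_l$, of modulus close to $0.8\rho_0$, such that:

- the discs of radius $0.9\rho_0$ about the $t_l$ cover $\{|t|\le1.5\rho_0\}$;
- $f^n\circ g$ is holomorphic at $(x,t_l)$, with value $y_l\in X^0$.

The second condition excludes only a discrete set of times. Take $n'$ with $R_{n'}(y_l)>0.9\rho_0$ for all $l$. The identity
$$f^{n+n'}\circ g_{t_l+s}=(f^{n'}\circ g_{\lambda^ns})\circ(f^n\circ g_{t_l})$$
extends $f^{n+n'}\circ g$ to each of these discs. The extensions agree, because the discs are convex and all contain $0$. So $R_{n+n'}(x)>\rho_0$, a contradiction.

### Step 2. Reduction modulo $p$

Enlarge $R$ so that $X^0$, the $v_i$ and their eigenvalues are defined over it.

**Claim.** *After localizing $R$, the foliation $\mathcal D$ is closed under $p$-th powers on every closed fibre.*

Fix a transcendence basis $x_1,\dots,x_d$ of the function field. For $w=\sum w_j\,\partial/\partial x_j$, let $\mathrm h(w)$ be the nef Cartier b-class obtained by pulling back $\mathcal O(1)$ under $[1:w_1:\dots:w_d]$.

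If $w$ is an eigenfield on a reduction, then $w\circ f^n$ is a constant multiple of $J_nw$, where $J_n$ is the Jacobian matrix of $f^n$. Bounding the poles of $J_n$ and $J_n^{-1}$ gives
$$-C_nL\le f^{n*}\mathrm h(w)-\mathrm h(w)\le C_nL .$$
For each $n$, this holds over a dense open subset of $\operatorname{Spec}R$, with $C_n$ independent of $w$ and of the reduction.

It follows that the degrees $\mathrm h(w)\cdot L^{d-1}$ of eigenfields are bounded over some dense open subset of $\operatorname{Spec}R$. Otherwise, as $R$ is countable, they would tend to infinity along a generic sequence of reductions. Dividing $\mathrm h(w)$ by its degree would then contradict Lemma 2.2.

Eigenfields of bounded degree, together with their eigenvalues, form a constructible family over $R$. On the geometric generic fibre they all lie in the span of the $v_i$ over the constants. After localizing $R$, the same holds on every geometric fibre.

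In characteristic $p$, the derivation $v_i^p$ is zero or an eigenfield. So it is a constant linear combination of the $v_j$. Hence $(v_i,v_i)^p$ is tangent to $\mathcal D$, and Jacobson's formula gives the claim.

### Step 3. The foliation $\mathcal D$ is algebraically integrable

We adapt the method of the Chudnovskys, André and Bost [Bo]. The change is that we compose with a high iterate of $F=f\times f$ before making the analytic estimate.

**Arithmetic set-up.** Let $K$ be the function field of $X\times X$ over $\operatorname{Frac}R$. Choose $z_1,\dots,z_k\in K$ and a basis $D_1,\dots,D_k$ of $\mathcal D$ with $D_iz_j=\delta_{ij}$. The $D_i$ commute. Choose a ring
$$O=\mathbb Z[y_1,\dots,y_N,1/\eta][\theta]$$
with fraction field $K$, where the $y_i$ are algebraically independent, $\eta\in\mathbb Z[y]$, and $\theta$ is integral over $\mathbb Z[y]$. By enlarging $\eta$, we arrange that:

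- $O$ is étale over $\mathbb Z[y]$;
- $\operatorname{Spec}O$ is open in the model of $X^0\times X^0$ and smooth over $R$;
- the $D_i$ and the $(v_i,v_i)$ are bases of the same module of derivations of $O$.

By Step 2, on each closed fibre $D_i^p$ is tangent to $\mathcal D$. It kills the $z_j$, so it vanishes. Since $O/pO$ is reduced, $D_i^pO\subset pO$ for every prime $p$.

Say that $a\in O$ has *size at most $s$* if $\eta^ea=\sum_{l<\deg\theta}Q_l(y)\theta^l$, with $Q_l\in\mathbb Z[y]$, where $e$, the degrees of the $Q_l$, and the logarithms of the absolute values of their coefficients are at most $s$. Below, $C$ denotes constants independent of the parameters $\rho,n,j$. Put
$$\Delta_m=\prod_{p\mid\eta}p^m\cdot\prod_pp^{\lfloor m/(p(p-1))\rfloor}\le e^{Cm}.$$
If $a$ has size at most $s$ and $|\alpha|=m$, then
$$\Delta_mD^\alpha a/\alpha!\ \text{ lies in $O$ and has size at most }C(s+m).\tag{1}$$
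For integrality, note that $D^\alpha a$ is divisible by $p^{\sum\lfloor\alpha_i/p\rfloor}$, while
$$v_p(\alpha!)-\sum\lfloor\alpha_i/p\rfloor\le m/(p(p-1)).$$
For the size, each differentiation increases degrees by a bounded amount, and multiplies coefficients by at most a constant times the degree. After $m$ steps they are at most $m!\,e^{C(s+m)}$, and $m!\le k^m\alpha!$.

Fix a small ball $\Omega\Subset(\operatorname{Spec}O)(\mathbb C)$ in the coordinates $y$, with Lebesgue measure normalized to $1$. If $a\ne0$ has size at most $s$, with $s\ge1$, then
$$|a|\ge e^{-Cs}\ \text{ on a subset of $\Omega$ of measure greater than }1/2.\tag{2}$$
Indeed, the norm of $\eta^ea$ is a nonzero integer polynomial of degree at most $Cs$. The Cartan–Remez inequality gives such a lower bound for it, and the other conjugates are at most $e^{Cs}$.

**The auxiliary series.** For $a\in K$, let
$$\hat a=\sum_\alpha D^\alpha a\,\tau^\alpha/\alpha!\in K[[\tau_1,\dots,\tau_k]]$$
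be its expansion along the generic leaf. Suppose that $\mathcal D$ is not algebraically integrable. Then there are $a_1,\dots,a_{k+1}\in K$ whose expansions are algebraically independent over $K$. The same holds for the $a_l\circ F^n$, because $F^n$ is generically finite and preserves $\mathcal D$.

Fix $n$, to be chosen below, and write $a_l\circ F^n=b_l/b_0$ with $b_0,\dots,b_{k+1}\in O$. Let $j$ be large in terms of $n$, and put $M=\lfloor j^{1+1/(2k)}\rfloor$. The monomials $b^\beta$ with $|\beta|=j$ have size at most $C_nj\le M$. We look for
$$S=\sum_{|\beta|=j}c_\beta\,\hat b^\beta,\qquad c_\beta\in\mathbb Z[y],\quad\deg c_\beta\le M,$$
vanishing to order at least $M$.

By (1), this imposes at most $CM^{k+N}$ integer linear equations, with coefficients at most $e^{CM}$. There are at least $C^{-1}j^{k+1}M^N$ unknowns. Siegel's lemma gives a nonzero solution with coefficients at most $e^{CM}$.

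By algebraic independence, $S\ne0$. Let $m\ge M$ be its order, and let $q$ be $\Delta_m$ times a nonzero coefficient of degree $m$. By (1), $q\in O$ has size at most $Cm$.

**The analytic estimate.** Choose $0<\delta<1$ such that all compositions of $k$ flows of the $(v_i,v_i)$, with times at most $2\delta$, move $\Omega$ within a compact subset of $(\operatorname{Spec}O)(\mathbb C)$. Fix $\rho>1$.

Almost every $z\in\Omega$ defines an injection $O\to\mathbb C$. The fibre containing such a point comes from a conjugate of $(X,f)$ under $\operatorname{Aut}\mathbb C$. This conjugate is hyperbolic, so Step 1 applies to it.

For each $i$, parametrize the leaf through $z$ by composing the $k$ flows with times $t_1,\dots,t_k$, applying the $i$-th flow last. By Step 1, for $n\ge n(z,\rho)$ the ratios $b_l/b_0$ extend meromorphically to the polydisc
$$|t_i|<2\rho,\qquad |t_{i'}|<2\delta\quad(i'\ne i).$$
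Choose $n$ so that this holds, for all $i$, on a set of $z$ of outer measure greater than $1/2$.

The ratios are holomorphic at the origin. So they have a common holomorphic denominator on the polydisc that does not vanish at the origin. Thus the specialization of $S$ at $z$, multiplied by the $j$-th power of a unit independent of $j$, extends holomorphically to the polydisc. On the polydisc of half the size, it is bounded by $e^{CM}C(z,n,\rho)^j$.

The degree $m$ part of $S$ in the variables $t$ does not depend on the order of the flows. Every monomial of degree $m$ has exponent at least $m/k$ in some $t_i$. Apply Cauchy's inequality on the corresponding polydisc. The linear change from $t$ to $\tau$ is bounded on $\Omega$, so
$$|q(z)|\le e^{Cm}\,C(z,n,\rho)^j\,\rho^{-m/k}.$$
Since $m/j\to\infty$, for large $j$ we have $|q|\le e^{(C+1)m}\rho^{-m/k}$ on a set of outer measure greater than $1/2$. For $\rho$ large this contradicts (2).

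### Step 4. The flows are birational

Let $h$ be a tuple of $2d-k$ independent rational first integrals of $\mathcal D$. At a general point $(x_0,x_1)$, the tangent space of $\mathcal D$ meets $0\oplus T_X$ trivially. So $h(x_0,\cdot)$ is an immersion at $x_1$. The flow $g_t$ of $v=v_i$ satisfies
$$h(g_tx_0,g_tx)=h(x_0,x)\tag{3}$$
for $x$ near $x_1$ and $t$ in a small disc. Hence each germ $g_t$ is algebraic.

Fix $t$, and let $U\subset X^0$ be a Zariski open set over which this algebraic map is unramified. Choose a connected open set $\Omega'\Subset X^0$, containing $x_1$, such that $\pi_1(\Omega'\cap U)$ surjects onto $\pi_1(U)$. By Step 1, for large $n$ the algebraic map $f^n\circ g_t$ is single-valued on $\Omega'$. It has no monodromy, so it is rational.

For fixed $n$ and a fixed degree bound, rationality of $f^n\circ g_t$ is an analytic condition on $t$, given by rank conditions on Taylor coefficients. The disc is uncountable, so a single $n$ works for all $t$ in it.

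For small $t$, the rational map $f^n\circ g_t$ equals $g_{\lambda^nt}\circ f^n$ near every point of a general fibre of $f^n$. It therefore factors through $f^n$, and $g_{\lambda^nt}$ is rational. Thus all small-time flows of the $v_i$ are birational.

### Step 5. The group

Every element $g$ of the group generated by these flows satisfies (3). For general $x_0$, its graph is therefore a component of
$$\{(x,y):h(gx_0,y)=h(x_0,x)\}.$$
By Bézout's theorem these graphs have bounded degree. By Weil's regularization theorem ([We]; see [Ca3, §2]), a subgroup of $\operatorname{Bir}(X)$ of bounded degree lies in an algebraic group acting on a projective model. Let $G$ be its Zariski closure. Then $G$ is connected and $\mathfrak e\subset\operatorname{Lie}G$.

Consider the algebraic subgroup $\{(g,g'):f\circ g=g'\circ f\}$ of $G\times G$. It contains the pairs $(g_t,g_{\lambda t})$, so both projections are onto. The first is injective because $f$ is dominant. So this subgroup is the graph of an isogeny $\sigma$. In particular, $\operatorname{Lie}G$ is $f^*$-stable, and general stabilizers are finite by Lemma 2.1(c).

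There is no subgroup $N\cong\mathbb G_a$ or $\mathbb G_m$ on which $\sigma$ restricts to an automorphism. Otherwise the rational quotient $X\dashrightarrow X/N$ would contradict Lemma 2.1(b).

Let $G_{\rm aff}$ be the maximal connected affine subgroup of $G$. Its unipotent radical is trivial, since otherwise an eigenline of $\sigma$ in the centre of that radical would be such an $N$. Its derived group is also trivial. Indeed, an automorphism of a nonzero semisimple Lie algebra fixes a nonzero vector [BM], so $\sigma$ would fix a positive-dimensional affine subgroup pointwise.

Hence $G_{\rm aff}$ is a torus and $G$ is semi-abelian. It has only countably many finite subgroups and acts faithfully, so the general stabilizer is trivial. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** By Proposition 4.1, some cover, lifting $f^n$, carries an eigenfield tangent to the foliation. Let $\lambda$ be its eigenvalue. Its image in $T_{\mathcal F}$ is a subvariety $\Sigma$ that is generically finite over $X$. The map $\lambda^{-1}Df^n$ sends the general fibre $\Sigma_x$ injectively, hence bijectively, to $\Sigma_{f^n(x)}$.

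So $f^n$ lifts to the variety of orderings of these fibres, and the lift commutes with the symmetric group. A periodic component is a Galois cover $(X',f')$ whose group $\Gamma$ commutes with $f'$. The first entry of the ordering is an eigenfield tangent to $\mathcal F'$.

Apply Theorem D to $f'$. Let $\mathfrak w\ne0$ be the subspace of $\mathfrak e$ tangent to $\mathcal F'$, and let $A\subset G$ be the Zariski closure of $\exp\mathfrak w$. Since $\mathfrak w$ is stable under $f'$ and $\Gamma$, we have $\sigma(A)=A$, and $\Gamma$ normalizes $A$.

The stabilizer of $\mathcal F'$ in $G$ is closed and contains $\exp\mathfrak w$, so it contains $A$. Finally, the orbits of $A$ are not tangent to $\mathcal F'$, because $\mathcal F'$ is purely transcendental. ∎

**Proof of Corollary B.** The foliation is purely transcendental, since otherwise its algebraic part would give an invariant fibration. Apply Theorem A. The quotient $X\dashrightarrow(X'/A)/\Gamma$ has positive-dimensional fibres, so its base is a point. Thus $X'$ is birational to $A$. The map $f'$ and the elements of $\Gamma$ are affine, and $\mathcal F'$ is translation invariant. ∎

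**Proof of Corollary C.** An algebraically integrable codimension one foliation is defined by an exact form. Otherwise we may replace $\mathcal F$ by $\mathcal F^{tr}$, using Lemma 2.1(a), and apply Theorem A.

Choose $v\in\operatorname{Lie}A$ not tangent to $\mathcal F'$, and a rational 1-form $\omega$ defining $\mathcal F'$. Since the flow of $v$ preserves $\mathcal F'$, the form $\omega/\omega(v)$ is closed (see [LRT, §4.1]). This proves the Conjecture for $f$.

In particular, $\mathcal F^{tr}$ is transversely projective. The induced map has no nonconstant invariant function, so it has a Zariski dense orbit [AC]. By [LPRT, §1.4], a map with a Zariski dense orbit that preserves a purely transcendental, transversely projective codimension one foliation is birationally a finite quotient of an affine map of a commutative algebraic group $A_0$.

After passing to an iterate, we may take $A_0$ connected. It is semi-abelian by the argument of Step 5. The Gauss map of the foliation on $A_0$ is equivariant, so it is constant by Lemma 2.1(a). Hence the foliation is linear. ∎
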